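\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{mathtools,amsfonts,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\usepackage[algo2e,ruled,linesnumbered]{algorithm2e}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Refine}{\textsf{Refine}}

\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{conjecture}{Conjecture}

\title{Robust PCA for Every Low-Rank Matrix}
\author{Claude}
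\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider robust PCA when the only assumption on the clean data is a bound on its rank. An adversary receives a random $\eps$ fraction of the entries of an $n\times n$ matrix of rank $k$, for any fixed $\eps<1/2$, and replaces them by arbitrary values. The matrix need not be incoherent, well conditioned or random, and its entries may differ in size by exponential factors.

We give a deterministic polynomial-time algorithm that recovers the matrix \emph{exactly} outside $O(k\sqrt n)$ rows and columns. Under the planted clique conjecture, this bound is optimal up to a factor $n^{o(1)}$ for every $k\le\sqrt n$. The algorithm also tolerates missing entries, dense noise, and rows and columns that are corrupted entirely. It repeatedly solves a convex program and rescales the rows and columns. The analysis combines a variant of Forster's isotropy argument, which confines the error of each step to a few rows and columns, with a maximum-weight matching potential, which shows that these losses do not accumulate.
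\end{abstract}

\section{Introduction}

Robust PCA asks for a low-rank matrix $L$, given a copy in which some entries have been overwritten. Cand\`es, Li, Ma and Wright~\cite{CLMW11} showed that a convex program recovers $L$ exactly from a constant fraction of randomly located corruptions, provided that $L$ is \emph{incoherent}, that is, its singular vectors are spread evenly over the coordinates. Some hypothesis is needed to recover every entry, since a matrix with a single nonzero entry looks like a corruption of zero. But incoherence also excludes matrices that present no such ambiguity. It can be destroyed just by changing the units in which the coordinates are measured.

Kong, Qiao and Sen~\cite{KQS24} asked what can be recovered when the underlying subspace is arbitrary. They considered Gaussian data in an unknown $k$-dimensional subspace of $\R^d$, with $s$ random coordinates of each point corrupted. Their algorithm first learns the subspace, assuming $ks=O(d)$, and then denoises each point, with nearly optimal $\ell_1$ error when $ks^2=O(d)$. The first assumption says that a typical set of $k$ coordinates contains no corruption, so it limits the corruption rate to $O(1/k)$. They left open whether anything is possible when $ks\gg d$, and whether one can do without a separate step that exploits Gaussianity.

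We answer both questions positively, in a setting with no distribution on the data at all. For \emph{every} low-rank matrix and every corruption rate below $1/2$, all but a few rows and columns can be recovered exactly in polynomial time. We also determine how many rows and columns an efficient algorithm has to give up.

\subsection{Problem Setup}

\paragraph{Notations.} Matrices are $n\times d$, with one data point per row, and $N\coloneqq n+d$. A \emph{line} is a row or a column. A set of lines \emph{covers} the entries that lie on them, and a statement holds \emph{outside} the set if it holds at every other entry. A \emph{matching} is a set of entries no two of which share a line. The norms $\|A\|_1$ and $\|A\|_\infty$ are entrywise, while $\|A\|$, $\|A\|_F$ and $\|A\|_*$ are the operator, Frobenius and nuclear norms. The singular values of $A$ are $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$. Constants hidden by $O(\cdot)$ are absolute, except that they may depend on a parameter declared to be fixed.

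\begin{problem}[Recovery of an Arbitrary Low-Rank Matrix]\label{prob:main}
An unknown matrix $L$ has rank at most $k$, where $k\ge1$. Each entry is placed in the observed set $\Omega$ independently with probability $p$. Each observed entry is placed in an unknown set $S$ independently with probability $\eps<1/2$. An adversary who knows $L$, $\Omega$ and $S$ chooses values $(M_{ij})_{(i,j)\in\Omega}$ subject to $M_{ij}=L_{ij}$ on $\Omega\setminus S$. Given these values and $k,p,\eps$, the goal is to recover as much of $L$ as possible.
\end{problem}

Robust PCA is the case $p=1$. All inputs are rational numbers written in binary. The algorithms are also given a bound $B\ge\|L\|_\infty$. It affects only the running time, and only through $\log B$. Our guarantees are stated in terms of
\begin{equation}\label{eq:lambda}
\gamma\coloneqq p(1-2\eps),\qquad
\lambda\coloneqq\left\lceil\frac{C_0}{\gamma}\left(\sqrt{(p-\gamma^2)N}+\sqrt{\log N}\right)\right\rceil,
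\end{equation}
where $C_0$ is a large absolute constant. If $p=1$ and $\eps$ is bounded away from $1/2$, then $\lambda=O(\sqrt{\eps N+\log N})$.

\subsection{Our Results}

\begin{theorem}[Exact recovery]\label{thm:exact}
There is a deterministic polynomial-time algorithm for Problem~\ref{prob:main} with the following guarantee. With probability at least $1-N^{-10}$ over $(\Omega,S)$, simultaneously for all integer matrices $L$ of rank at most $k$ and all choices of the adversary, the output is equal to $L$ outside $O(\lambda k)$ lines.
\end{theorem}

Take $n=d$ and fix $\eps<1/2$. For $p=1$, at most $O(k\sqrt n)$ lines are lost, so a submatrix with $99\%$ of the rows and columns is recovered exactly whenever $k\le c\sqrt n$ for a small constant $c>0$. The same conclusion holds with only $O(n(k^2+\log n))$ observed entries. Neither bound depends on the coherence, the condition number or the bit length of $L$. The algorithm does not report which lines are lost. This cannot be expected, since changing any one entry of $L$ raises its rank by at most one.

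Integrality is used only for a final rounding. Theorem~\ref{thm:exact} is the case $\delta=1/3$, $q=0$ of the following statement.

\begin{theorem}[Stable recovery]\label{thm:stable}
With probability at least $1-N^{-10}$ over $(\Omega,S)$, the following holds for all $\delta>0$ and $q\ge0$. Let $L$ be any real matrix within nuclear-norm distance $\lambda k\delta$ of a matrix of rank at most $k$. Allow the adversary, in addition, to overwrite all observed entries on $q$ lines of its choice. Then Algorithm~\ref{algo:main} outputs $\hat L$ with $|\hat L_{ij}-L_{ij}|\le\delta$ outside $O(\lambda k+q)$ lines. Its running time is polynomial in $N$, the input length and $\log(B/\delta)$.
\end{theorem}

Both factors in the bound $k\sqrt n$ are necessary for efficient algorithms.

\begin{theorem}[Optimality]\label{thm:lower}
Fix $\eps,\eta\in(0,1/2)$ and an efficiently computable $k=k(n)$ with $1\le k\le\sqrt n$. Let $n=d$ and $p=1$. Assume the planted clique conjecture at edge density $\eps$ (Conjecture~\ref{conj:pc}). Then no randomized polynomial-time algorithm recovers every $0/1$ matrix of rank at most $k$ outside $kn^{1/2-\eta}$ lines, against every adversary, with probability at least $2/3$.
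\end{theorem}

Lost rows can be traded for lost columns, which yields guarantees for individual data points.

\begin{corollary}[Recovery of data points]\label{cor:points}
In the setting of Theorem~\ref{thm:exact}, each of the following can be done in polynomial time.
\begin{enumerate}
\item[(a)] Given $a,b>0$ with $ab\ge C_1\lambda^2k^2$, where $C_1$ is an absolute constant, recover $L$ outside at most $a$ rows and $b$ columns.
\item[(b)] Output one matrix in which, for every $u\in\{1,\dots,n\}$, the $u$-th worst row has $O(\lambda^2k^2/u)$ wrong entries. In total, $O(\lambda^2k^2\log N)$ entries are wrong.
\end{enumerate}
\end{corollary}

To compare with~\cite{KQS24}, suppose that $n\ge d\gg\log n$ and that $s\le0.49d$ random coordinates of each row are corrupted. For a suitable $\eps=O((s+\log n)/d)$ with $\eps\le0.495$, every row of $S$ has at least $s$ entries with high probability. The adversary may confine itself to a random $s$ of them, so this model reduces to ours. By part~(a), $99\%$ of the data points are recovered exactly outside a common set of $O(k^2(s+\log n)/d)$ coordinates. This holds for arbitrary data, and it reaches $ks=\Theta(d^{3/2})$. For Gaussian data with $ks^2=O(d)$, the $\ell_1$ bound of~\cite{KQS24} has the better dependence on $k$ and may need fewer samples.

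Finally, when the rank is somewhat smaller, a purely qualitative condition is enough to recover everything.

\begin{corollary}[General position]\label{cor:generic}
Fix $\eps<1/2$, and let $n=d$ and $p=1$. Let $L$ be an integer matrix of rank $k\le c\,(n/\log^2n)^{1/5}$ whose $k\times k$ minors are all nonzero, where $c=c(\eps)>0$. A randomized polynomial-time algorithm outputs $L$ itself with probability at least $0.9$.
\end{corollary}

\section{An Overview of Our Approach}

The rows and columns of $L$ may live on very different scales, as in $L_{ij}=2^{i+j}\ip{u_i}{v_j}$. An error bound proportional to a norm of $L$ then says nothing about most entries. We therefore give each line its own unit of measurement, and try to halve these units in every round. The number of rounds grows with the bit length of $L$, so we cannot afford to discard even one new line per round.

\paragraph{A certificate that ignores scale.} The only property of the random pattern that we use is a matrix form of the nullspace property. For every matrix $A$, the $\ell_1$ mass on the clean entries exceeds the mass on the corrupted entries by at least $\gamma(\|A\|_1-\lambda\|A\|_*)$. Now suppose that the $\ell_1$ loss, divided by $\gamma$, has a subgradient of operator norm $O(\lambda)$ at some estimate $Z$. The subgradient records only signs, and rescaling lines does not change signs. Hence \emph{every} rescaling $A$ of the residual $L-Z$ satisfies $\|A\|_1=O(\lambda)\|A\|_*$. We call such a residual \emph{thin}.

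By choosing the rescaling that balances a factorization of the residual, we show that a thin matrix of rank $O(k)$ is supported on $O(\lambda k)$ lines (Lemma~\ref{lem:cover}). The extremal example consists of $k$ disjoint all-ones blocks of side $\lambda$. It is also the hard instance in Theorem~\ref{thm:lower}.

\paragraph{Keeping the rank low.} Penalizing the nuclear norm produces such a subgradient, but the solution $Z$ may have high rank. We add a proximal term that pulls $Z$ towards the current estimate $X$, and prove that excess rank can only come from lines on which $X$ is inaccurate (Lemma~\ref{lem:local}). More precisely, those lines carry a constant share of the leverage scores of $Z$. Setting aside lines in proportion to their scores restores approximately low rank. The number of lines \emph{flagged} in this way is proportional to the number of inaccurate lines.

\paragraph{Why the losses do not accumulate.} After one round, the error is small outside the flagged lines and outside $O(\lambda k)$ \emph{hidden} lines, which we cannot identify. We enlarge the units of the flagged lines and halve all others. This is the wrong decision on hidden lines, whose errors may become exponentially large in their own units. To account for this, we weight each entry by the logarithm of its error and track the maximum weight of a matching. Hidden lines add only $O(\lambda k)$ to this potential per round, and every other entry of the matching subtracts at least one. So on average the matching has $O(\lambda k)$ entries, and only $O(\lambda k)$ lines are flagged. All but $O(\lambda k)$ lines therefore spend most rounds at the finest unit.

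\section{Related Work}

\paragraph{Comparison to [Kelner-Li-Liu-Sidford-Tian, FOCS'23].} Apart from~\cite{KQS24}, the closest result is the partial matrix completion theorem of~\cite{KLLST23}. It recovers $99\%$ of the rows and columns of an arbitrary rank-$k$ matrix to high accuracy from $\tilde O(n^{1+o(1)}k)$ random entries. We take from that work the goal of being correct on a large unknown submatrix. It also uses the principle that the few large entries of a low-rank matrix lie on few lines. However, it allows only noise of small Frobenius norm, and it drops lines whose observed residual is large. With gross corruptions, every line has a large observed residual. Without corruptions, their algorithm is much faster than ours and has a better dependence on $k$, while our sample size avoids the factor $n^{o(1)}$ and the dependence on the accuracy.

\paragraph{Robust PCA under incoherence or boundedness.} Exact decomposition goes back to~\cite{CLMW11,CSPW11}; see \cite{CJSC13,Li13} for missing entries and~\cite{XCS12} for corrupted columns. For random corruptions, the known results recover every entry if $\mu k\log^2n=O(n)$, where $\mu$ bounds both the standard and the joint incoherence. They thus allow larger ranks than ours when $\mu$ is small, and give nothing when $\mu$ is of order $n/k$. Other works~\cite{ANW12,KLT17,EvdG18} assume an entrywise bound instead, and obtain errors that grow with that bound. Our proof of the nullspace property uses symmetrization and contraction, which are standard tools in that literature.

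\paragraph{Coherent matrices.} Coherence can be accommodated by tailoring the sampling or corruption probabilities to the leverage scores~\cite{CBSW15,ZZL15}, or by supplying a suitable dictionary~\cite{LL14}. Row and column weights that even out the leverage scores appear in~\cite{CBSW15}. Wang, Zhang and Zhang~\cite{WZZ14} proposed learning such weights from the data. Their estimates for completion depend on the condition number, and their evidence for robust PCA is experimental.

\paragraph{Isotropy and filtering.} Lemma~\ref{lem:cover} is a regularized, two-sided version of the argument behind Forster's sign-rank bound~\cite{For02}. Radial isotropy was used for subspace recovery by Hardt and Moitra~\cite{HM13}. Diakonikolas, Park and Tzamos~\cite{DPT21} combined it with $\ell_1$ minimization for exact regression under Massart noise, which corresponds to our problem with a known subspace. There the rescaling is computed from clean covariates, which we do not have. Our flagging rule follows the filtering method of robust statistics~\cite{DKKLMS16} and the charging argument for vertex cover~\cite{BE81}. The scores are a variant of ridge leverage scores~\cite{AM15}.

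\paragraph{Computational lower bounds.} Chen~\cite{Che15} used planted clique to show that exact decomposition is hard for ranks above $\sqrt n$, even under standard incoherence. Theorem~\ref{thm:lower} builds on this connection. It applies to partial recovery and to every smaller rank.

\section{Proof of the Recovery Guarantee}\label{sec:upper}

This section proves Theorem~\ref{thm:stable}, and with it Theorem~\ref{thm:exact}.

\subsection{A Nullspace Property for Matrices}

Let $\xi_{ij}$ equal $1$ on $\Omega\setminus S$, $-1$ on $S$, and $0$ elsewhere.

\begin{definition}\label{def:good}
The pattern $\xi$ is \emph{$(\gamma,\lambda)$-good} if every real matrix $A$ satisfies
\[
\frac1\gamma\sum_{i,j}\xi_{ij}|A_{ij}|\ \ge\ \|A\|_1-\lambda\|A\|_* .
\]
\end{definition}

Padding with zeros shows that goodness passes to submatrices.

\begin{lemma}\label{lem:good}
With the parameters~\eqref{eq:lambda}, $\xi$ is $(\gamma,\lambda)$-good with probability at least $1-N^{-10}$.
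\end{lemma}

\begin{proof}
We use two published results. The first is the contraction principle~\cite[Theorem~4.12]{LT91}. For a bounded set $\mathcal T\subseteq\R^m$, independent uniform signs $s_i$, and a convex nondecreasing $\Phi:\R_+\to\R_+$, it gives
\[
\E\,\Phi\Big(\tfrac12\sup_{t\in\mathcal T}\Big|\sum_is_i|t_i|\Big|\Big)\le\E\,\Phi\Big(\sup_{t\in\mathcal T}\Big|\sum_is_it_i\Big|\Big).
\]
The second is \cite[Corollary~3.12]{BvH16}, applied to a symmetric dilation. If an $n\times d$ matrix $\zeta$ has independent symmetric entries of variance $v$ that are bounded by $2$, then $\Pr[\|\zeta\|\ge3\sqrt{vN}+t]\le Ne^{-t^2/C}$ for all $t\ge0$, with $C$ absolute.

The entries of $\xi$ have mean $\gamma$ and variance $p-\gamma^2$. Let $\xi'$ be an independent copy and put $\zeta=\xi'-\xi$, so that $v=2(p-\gamma^2)$. Define
\[
Y\coloneqq\sup_{\|A\|_*\le1}\Big|\sum_{i,j}(\gamma-\xi_{ij})|A_{ij}|\Big| .
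\]
It suffices to show that $Y\le\gamma\lambda$. By Jensen's inequality, followed by contraction conditionally on $(|\zeta_{ij}|)$,
\[
\E\,\Phi(Y/2)\le\E\,\Phi\Big(\tfrac12\sup_{\|A\|_*\le1}\Big|\sum_{i,j}\zeta_{ij}|A_{ij}|\Big|\Big)\le\E\,\Phi(\|\zeta\|).
\]
Take $\Phi(x)=\max\{x-x_0,0\}$ with $x_0=3\sqrt{vN}+C'\sqrt{\log N}$. For large $C'$, the right side is at most $N^{-10}$. By Markov's inequality, $Y\le2x_0+2\le\gamma\lambda$ with probability at least $1-N^{-10}$.
\end{proof}

The rest of this section is deterministic. It applies to any $(\gamma,\lambda)$-good pattern with rational $\gamma>0$ and integer $\lambda\ge1$.

\subsection{Thin Matrices Are Covered by Few Lines}

For $t>0$, define the \emph{soft rank}
\[
\rk_t(A)\coloneqq\sum_a\min\{\sigma_a(A)/t,\,1\}=\min_{A=A_1+A_0}\big(\rank(A_1)+\|A_0\|_*/t\big).
\]
The two expressions agree: splitting the singular value decomposition at $t$ attains the first, and every decomposition satisfies $\sigma_{\rank(A_1)+a}(A)\le\sigma_a(A_0)$. The second expression shows that soft rank is subadditive. The first shows that it does not increase when we pass to a submatrix or multiply by a matrix of operator norm at most one, and that $\rk_{t/c}(A)\le c\rk_t(A)$ for $c\ge1$.

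\begin{definition}
A \emph{rescaling} of $R$ is a matrix $DRD'$ with $D,D'$ diagonal and nonnegative. The matrix $R$ is \emph{$\Lambda$-thin} if every rescaling $A$ of $R$ satisfies $\|A\|_1\le\Lambda\|A\|_*$.
\end{definition}

\begin{lemma}\label{lem:cover}
If $R$ is $\Lambda$-thin and $\theta>0$, then $|R_{ij}|\le\theta$ outside at most $8\Lambda\rk_{\theta\Lambda}(R)$ lines.
\end{lemma}

\begin{proof}
Dividing $R$ by $\theta$, we may assume $\theta=1$. Among all families of vectors $u_i,v_j\in\R^N$ with $\ip{u_i}{v_j}=R_{ij}$, choose one that minimizes
\[
\sum_i\log(1+\|u_i\|^2)+\sum_j\log(1+\|v_j\|^2).
\]
A minimizer exists, because the feasible set is closed and nonempty and the objective is coercive. Put $\bar u_i=u_i/\sqrt{1+\|u_i\|^2}$ and $\bar v_j=v_j/\sqrt{1+\|v_j\|^2}$. For every symmetric $Y$, the vectors $e^{tY}u_i$ and $e^{-tY}v_j$ are also feasible. Differentiating at $t=0$ gives
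\[
\sum_i\bar u_i\bar u_i^\top=\sum_j\bar v_j\bar v_j^\top\eqqcolon\Sigma .
\]
Let $\bar U$ and $\bar V$ have rows $\bar u_i^\top$ and $\bar v_j^\top$, and let $A=\bar U\bar V^\top$. The matrix $A^\top A=\bar V\Sigma\bar V^\top$ has the same nonzero eigenvalues as $\Sigma^2$. Therefore
\[
\nu\coloneqq\|A\|_*=\tr\Sigma=\sum_i\|\bar u_i\|^2=\sum_j\|\bar v_j\|^2 .
\]
The matrix $A$ is a rescaling of $R$ with entries in $[-1,1]$, so $\|A\|_F^2\le\|A\|_1\le\Lambda\nu$. The scaling factors are at most one, so $\sigma_a(A)\le\sigma_a(R)$ for all $a$. Let $r$ be the number of singular values of $R$ that are at least $\Lambda$, and let $z$ be the sum of the others. Then
\[
\nu\le\sqrt r\,\|A\|_F+z\le\sqrt{r\Lambda\nu}+z\le\frac\nu2+\frac{r\Lambda}2+z,
\]
which gives $\nu\le r\Lambda+2z\le2\Lambda\rk_\Lambda(R)$.

Remove the rows with $\|u_i\|>1$ and the columns with $\|v_j\|>1$. Each contributes more than $1/2$ to $\sum_i\|\bar u_i\|^2+\sum_j\|\bar v_j\|^2=2\nu$, so there are at most $4\nu$ of them. Outside these lines, $|R_{ij}|\le\|u_i\|\|v_j\|\le1$.
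\end{proof}

\subsection{Locating the Excess Rank}\label{sec:program}

Set $\tau\coloneqq120\lambda$ and $\kappa\coloneqq2k$. In this subsection and the next, we assume the following.
\begin{itemize}
\item The pattern $\xi$ is $(\gamma,\lambda)$-good, and $\rk_\tau(L)\le\kappa$.
\item There is a set $\Gamma$ of at most $q$ lines outside which $M_{ij}=L_{ij}$ for all $(i,j)\in\Omega\setminus S$.
\end{itemize}
These assumptions pass to submatrices. Given a current estimate $X$, let $Z$ be the unique minimizer of
\begin{equation}\label{eq:program}
\frac1\gamma\sum_{(i,j)\in\Omega}|M_{ij}-Z_{ij}|+2\lambda\|Z\|_*+\frac18\|Z-X\|_F^2 .
\end{equation}
Write its singular value decomposition as $Z=\sum_a\sigma_au_av_a^\top$, with all $\sigma_a>0$.

\begin{lemma}\label{lem:kkt}
There is a matrix $W$ with $\|W\|\le1$, and with $Wv_a=u_a$ and $W^\top u_a=v_a$ for all $a$, such that every rescaling $A$ of $L-Z$ that vanishes on the lines of $\Gamma$ satisfies
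\begin{equation}\label{eq:key}
\|A\|_1\le\lambda\|A\|_*+2\lambda\ip WA+\tfrac14\ip{Z-X}{A}.
\end{equation}
\end{lemma}

\begin{proof}
The optimality condition for~\eqref{eq:program} reads $G/\gamma=2\lambda W+\frac14(Z-X)$. Here $W$ is a subgradient of the nuclear norm at $Z$, so it has the stated properties. The matrix $G$ is supported on $\Omega$, has entries in $[-1,1]$, and satisfies $G_{ij}=\sgn(M_{ij}-Z_{ij})$ at observed entries with $M_{ij}\ne Z_{ij}$.

If $(i,j)\in\Omega\setminus S$ and $A_{ij}\ne0$, then $M_{ij}-Z_{ij}=L_{ij}-Z_{ij}$ has the sign of $A_{ij}$, so $G_{ij}A_{ij}=|A_{ij}|$. On $S$ we have $G_{ij}A_{ij}\ge-|A_{ij}|$. Thus $\ip GA\ge\sum_{i,j}\xi_{ij}|A_{ij}|$, and \eqref{eq:key} follows from goodness.
\end{proof}

Put $w_a=\min\{\sigma_a/\tau,1\}$. The \emph{score} of row $i$ is $\ell_i=\sum_aw_au_a(i)^2$, and the score of column $j$ is $\ell_j=\sum_aw_av_a(j)^2$. The scores of all lines add up to $2\rk_\tau(Z)$. For a set $K$ of lines, write $\ell(K)=\sum_{x\in K}\ell_x$. The next lemma assumes nothing about the size of the errors on $K$.

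\begin{lemma}\label{lem:local}
Let $K\supseteq\Gamma$ be a set of lines outside which $|L_{ij}-X_{ij}|\le1$. Let $\Delta$ equal $L-Z$ outside $K$, and zero on the lines of $K$. Then
\[
\max\big\{\rk_\tau(Z),\ \|\Delta\|_*/\tau\big\}\le30\kappa+15\,\ell(K).
\]
\end{lemma}

\begin{proof}
Let $P$ and $Q$ be the coordinate projections onto the rows and the columns not in $K$, so that $\Delta=P(L-Z)Q$. Split $Z=Z_1+Z_0$ and $L=L_1+L_0$, where index $1$ collects the singular values that are at least $\tau$. Then $\rank(L_1)+\|L_0\|_*/\tau\le\kappa$. Let $Y=P(L-Z_1)Q$, so that $\Delta=Y-PZ_0Q$. Define
\[
r=\rank(Z_1),\quad z=\frac{\|Z_0\|_*}\tau,\quad y=\frac{\|Y\|_*}\tau,\quad f=\frac{\|\Delta\|_F^2}{\tau^2},\quad\ell=\ell(K).
\]
We have $\rk_\tau(Z)=r+z$ and $\|\Delta\|_*/\tau\le y+z$. Finally, put $e_a=(I-P)u_a$, $g_a=(I-Q)v_a$ and $\beta_a=\|e_a\|^2+\|g_a\|^2$, so that $\ell=\sum_aw_a\beta_a$.

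\paragraph{Use optimality.} Since $Z-X=(L-X)-(L-Z)$, we have $\ip{Z-X}\Delta\le\|\Delta\|_1-\|\Delta\|_F^2$. Applying \eqref{eq:key} to $A=\Delta$ and dropping a nonnegative term gives
\[
\tfrac14\|\Delta\|_F^2\le\lambda\|\Delta\|_*+2\lambda\ip W\Delta .
\]
By the properties of $W$,
\[
(Pu_a)^\top W(Qv_a)=1-\|e_a\|^2-\|g_a\|^2+e_a^\top Wg_a\ge1-\tfrac32\beta_a .
\]
Multiply by $\sigma_a$ and sum over the indices with $\sigma_a<\tau$. This gives $\ip W{PZ_0Q}\ge\tau(z-\frac32\ell)$, and hence $\ip W\Delta\le\tau(y-z+\frac32\ell)$. It follows that $\frac14\tau^2f\le\lambda\tau(3y-z+3\ell)$. As $\tau=120\lambda$,
\begin{equation}\label{eq:one}
30f+z\le3y+3\ell .
\end{equation}

\paragraph{Bound the nuclear norm of $Y$.} Let $r'=r+\rank(L_1)$. Since $Y=P(L_1-Z_1)Q+PL_0Q$, the singular values of $Y$ after the first $r'$ sum to at most $\|L_0\|_*$. Since $Y=\Delta+PZ_0Q$ and $\|Z_0\|\le\tau$, the first $r'$ sum to at most $\sqrt{r'}\|\Delta\|_F+r'\tau$. Therefore
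\begin{equation}\label{eq:two}
y\le\sqrt{r'f}+r'+\|L_0\|_*/\tau\le\tfrac12f+\tfrac32(r+\kappa).
\end{equation}

\paragraph{Count the large singular values.} The function $\psi(x)=x/(x+\tau^2)$ is concave and operator monotone on $[0,\infty)$, and $\psi(0)=0$. For a positive semidefinite $A$ and an orthogonal projection $\Pi$, we have $\tr\psi(\Pi A\Pi)\ge\tr(\Pi\psi(A))$. To see this, sum Jensen's inequality $\psi(x^\top Ax)\ge x^\top\psi(A)x$ over an orthonormal eigenbasis of $\Pi A\Pi$ in the range of $\Pi$. We apply this to $Q$ and then to $P$. In between, we use $Z^\top PZ\preceq Z^\top Z$ and the fact that $Z^\top PZ$ and $PZZ^\top P$ have the same nonzero eigenvalues:
\begin{align*}
\tr\psi(QZ^\top PZQ)
&\ge\tr\psi(Z^\top PZ)-\tr\big[(I-Q)\psi(Z^\top PZ)\big]\\
&\ge\tr\psi(PZZ^\top P)-\tr\big[(I-Q)\psi(Z^\top Z)\big]\\
&\ge\sum_a\psi(\sigma_a^2)-\sum_a\psi(\sigma_a^2)\beta_a\ \ge\ \frac r2-\ell .
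\end{align*}
The last step uses $\psi(\sigma_a^2)\le w_a$ for all $a$, and $\psi(\sigma_a^2)\ge1/2$ when $\sigma_a\ge\tau$.

The left side equals $\sum_a\psi(\sigma_a(PZQ)^2)$. We have $\psi(x)\le\min\{1,x/\tau^2\}$ and $PZQ=PL_1Q+(PL_0Q-\Delta)$. Using $\|L_0\|_F^2\le\tau\|L_0\|_*$, the left side is thus at most
\[
\rank(L_1)+\|PL_0Q-\Delta\|_F^2/\tau^2\le\rank(L_1)+2\|L_0\|_*/\tau+2f\le2\kappa+2f .
\]
We conclude that
\begin{equation}\label{eq:three}
r\le4f+4\kappa+2\ell .
\end{equation}

\paragraph{Combine the bounds.} Inequalities \eqref{eq:two} and \eqref{eq:three} give $y\le6.5f+7.5\kappa+3\ell$. Substituting into~\eqref{eq:one} gives $10.5f+z\le22.5\kappa+12\ell$. Hence $r+z\le26.5\kappa+14\ell$ and $y+z\le30\kappa+15\ell$.
\end{proof}

\subsection{One Round of Refinement}

Algorithm~\ref{algo:refine} flags lines until the solution of~\eqref{eq:program} has low soft rank. It needs the solution and its scores only approximately (see Remark~\ref{rem:precision}). If the unflagged submatrix is empty, all scores are zero.

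\begin{algorithm2e}[ht]
\caption{$\Refine(M,X)$}\label{algo:refine}
\KwIn{Observations $M$ and an estimate $X$.}
\KwOut{A new estimate $X^+$ and a set $F$ of flagged lines.}
$F\gets\emptyset$, and $c_x\gets0$ for every line $x$\;
\While{true}{
Let $Z$ minimize~\eqref{eq:program} on the submatrix outside $F$, and let $(\ell_x)_{x\notin F}$ be its scores\;
Compute rationals $\tilde\ell_x\ge0$ with $\sum_{x\notin F}|\tilde\ell_x-\ell_x|\le1$\;
\lIf{$\sum_{x\notin F}\tilde\ell_x\le200\kappa$}{exit the loop}
$c_x\gets c_x+\tilde\ell_x/\max_{x'\notin F}\tilde\ell_{x'}$ for every $x\notin F$\;
Add to $F$ every line with $c_x\ge1$\;
}
Compute $\tilde Z$ with entries in $\frac18\Z$ and $\|\tilde Z-Z\|_\infty\le\frac18$\;
Take a maximal matching among the entries outside $F$ with $|\tilde Z_{ij}-X_{ij}|>2$, and add its rows and columns to $F$\label{line:matching}\;
Let $X^+$ equal $\tilde Z$ outside $F$, and $X$ on the lines of $F$\;
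\Return $(X^+,F)$\;
\end{algorithm2e}

\begin{lemma}\label{lem:refine}
Under the assumptions of Section~\ref{sec:program}, for every $X$, Algorithm~\ref{algo:refine} makes at most $N+1$ passes through its loop and has the following properties.
\begin{enumerate}
\item[(i)] $\|X^+-X\|_\infty\le2$.
\item[(ii)] There is a set $H$ of $O(\lambda k+q)$ lines such that $|L_{ij}-X^+_{ij}|\le1/4$ outside $F\cup H$.
\item[(iii)] If $|L_{ij}-X_{ij}|\le1$ outside some $m$ lines, then $|F|=O(m+\lambda k+q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every pass but the last flags a line of maximum score, which bounds the number of passes. Property~(i) follows from the maximality of the matching. In the last pass, the scores sum to at most $200\kappa+1$, so the final $Z$ has $\rk_\tau(Z)\le101\kappa$.

For (ii), let $R$ be the submatrix of $L-Z$ outside $F\cup\Gamma$, for the final $Z$ and $F$. Then $\rk_\tau(R)\le102\kappa$, and $|Z_{ij}-X_{ij}|\le3$ on this submatrix. For any rescaling $A$ of $R$, padded with zeros, \eqref{eq:key} gives $\|A\|_1\le3\lambda\|A\|_*+\frac34\|A\|_1$. So $R$ is $12\lambda$-thin. Apply Lemma~\ref{lem:cover} with $\Lambda=12\lambda$ and $\theta=1/8$, noting that $\theta\Lambda=\tau/80$. We get $|R_{ij}|\le1/8$ outside $96\lambda\rk_{\tau/80}(R)=O(\lambda k)$ lines. Let $H$ consist of these lines and $\Gamma$. Since $\|\tilde Z-Z\|_\infty\le1/8$, property~(ii) follows.

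For (iii), let $K$ consist of the $m$ given lines and $\Gamma$. In any pass, apply Lemma~\ref{lem:local} to the current submatrix and the lines of $K$ that are still unflagged. Counting flagged lines as having score zero, we obtain $\sum_x\ell_x\le60\kappa+30\ell(K)$, and so
\[
\sum_x\tilde\ell_x\le91\kappa+30\sum_{x\in K}\tilde\ell_x .
\]
If the loop does not exit, the left side exceeds $200\kappa$. The lines of $K$ then receive at least a $1/60$ share of the increase in $\sum_xc_x$. Every $c_x$ stays below $2$, so $\sum_xc_x\le120|K|$ throughout. Hence the loop flags at most $120|K|$ lines.

In the last pass $\ell(K)\le202\kappa$, so Lemma~\ref{lem:local} gives $\|\Delta\|_*=O(\lambda k)$. At most $|K|$ entries of the matching on Line~\ref{line:matching} are covered by $K$. Each of the others has $|\Delta_{ij}|>2-\frac18-1>\frac12$. The sum of $|\Delta_{ij}|$ over a matching is at most $\|\Delta\|_*$, because a signed partial permutation matrix has operator norm at most one. So the matching has at most $|K|+2\|\Delta\|_*$ entries, which proves~(iii).
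\end{proof}

\begin{remark}[Finite precision]\label{rem:precision}
Each pass takes polynomial time in the bit model. The optimality condition gives $\|Z-X\|_F\le4(N/\gamma+2\lambda\sqrt N)$. On this ball, the ellipsoid method~\cite{GLS88} minimizes~\eqref{eq:program} to additive accuracy $\alpha$, in time polynomial in the input length and $\log(1/\alpha)$. By strong convexity, the result is within Frobenius distance $\sqrt{8\alpha}$ of $Z$. The scores are the diagonal entries of $g\big(\big[\begin{smallmatrix}0&Z\\Z^\top&0\end{smallmatrix}\big]\big)$, where $g(x)=\min\{|x|/\tau,1\}$. Since $g$ is $1$-Lipschitz, $\|g(A)-g(A')\|_F\le\|A-A'\|_F$ for symmetric $A$ and $A'$. It therefore suffices to compute $Z$, and then an approximate spectral decomposition, to inverse polynomial additive accuracy.
\end{remark}

\subsection{Rescaling the Rows and Columns}

The full algorithm keeps an integer \emph{level} $h_x\ge0$ for each line, and measures entry $(i,j)$ in units of $2^{h_i+h_j}\delta$.

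\begin{algorithm2e}[ht]
\caption{Recovery of an Arbitrary Low-Rank Matrix}\label{algo:main}
\KwIn{Observations $M$, parameters $k,\gamma,\lambda,\delta$, and a bound $B\ge\|L\|_\infty$.}
\KwOut{An estimate $\hat L$.}
$\bar h\gets\max\{1,\lceil\log_4(B/\delta)\rceil\}$, \ $T\gets N\bar h$, \ $X^{(0)}\gets0$, \ and $h_x\gets\bar h$ for every line $x$\;
\For{$t=0,1,\dots,T-1$}{
Let $\D_t$ be the map that divides entry $(i,j)$ by $2^{h_i+h_j}\delta$\;
$(X^+,F_t)\gets\Refine(\D_tM,\D_tX^{(t)})$\;
$X^{(t+1)}\gets\D_t^{-1}X^+$\;
$h_x\gets h_x+4$ for $x\in F_t$, and $h_x\gets\max\{h_x-1,0\}$ for $x\notin F_t$\;
}
\Return the entrywise median of $X^{(0)},\dots,X^{(T-1)}$\;
\end{algorithm2e}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By Lemma~\ref{lem:good}, we may assume that the pattern is good. Write $\mu=\lambda k+q\ge1$. Levels are nonnegative, so $\D_tL$ is a rescaling of $L/\delta$ with factors at most one. Hence
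\[
\rk_\tau(\D_tL)\le\rk_\tau(L/\delta)\le k+\lambda k/\tau\le\kappa .
\]
Lemma~\ref{lem:refine} thus applies in every round, with clean matrix $\D_tL$ and with $\Gamma$ the set of overwritten lines. Let $H_t$ be the set given by its part~(ii), so that $|H_t|=O(\mu)$.

\paragraph{The potential.} Let $\D_T$ be defined by the final levels. For $0\le t\le T$, give entry $(i,j)$ the weight
\[
e^{(t)}_{ij}\coloneqq\log_2\max\big\{1,\ |\D_t(L-X^{(t)})_{ij}|\big\}.
\]
Let $\mathcal M_t$ be a matching of maximum weight among the entries of positive weight. Let $\Psi_t\ge0$ be its weight, and let $K_t$ be the set of its $2|\mathcal M_t|$ lines. No entry of positive weight can be added to $\mathcal M_t$, so
\begin{equation}\label{eq:outside}
|\D_t(L-X^{(t)})_{ij}|\le1\quad\text{outside }K_t .
\end{equation}
By the choice of $\bar h$, the matching $\mathcal M_0$ is empty and $\Psi_0=0$.

By Lemma~\ref{lem:refine}(i), $|\D_t(L-X^{(t+1)})_{ij}|\le2^{e^{(t)}_{ij}}+2\le2^{e^{(t)}_{ij}+2}$. By Lemma~\ref{lem:refine}(ii), the same quantity is at most $1/4$ outside $F_t\cup H_t$. Passing from $\D_t$ to $\D_{t+1}$ multiplies an entry by at most $2^{-3}$ if $F_t$ covers it, and by at most $2^2$ otherwise. So every entry with $e^{(t+1)}_{ij}>0$ is of one of two kinds:
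\begin{itemize}
\item It is covered by $F_t$, and $e^{(t+1)}_{ij}\le e^{(t)}_{ij}-1$.
\item It is covered by $H_t$ but not by $F_t$, and $e^{(t+1)}_{ij}\le e^{(t)}_{ij}+4$.
\end{itemize}
The matching $\mathcal M_{t+1}$ has at most $|H_t|$ entries of the second kind, and its weight under $e^{(t)}$ is at most $\Psi_t$. Therefore
\[
\Psi_{t+1}\le\Psi_t-|\mathcal M_{t+1}|+5|H_t| .
\]
Summing over $t$ gives $\sum_t|K_t|=O(\mu T)$. By \eqref{eq:outside} and Lemma~\ref{lem:refine}(iii), also $\sum_t|F_t|=O(\mu T)$.

\paragraph{Most lines are usually accurate.} Call a line \emph{late} in round $t$ if it belongs to $K_t$, or if its level at the start of the round is positive. Suppose that line $x$ is flagged in $\phi_x$ rounds. Then its level decreases in at most $\bar h+4\phi_x$ rounds. Whenever it starts a round at a positive level, it is either flagged or its level decreases. So this happens in at most $\bar h+5\phi_x$ rounds. The number of pairs $(x,t)$ such that $x$ is late in round $t$ is thus at most
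\[
N\bar h+5\sum_t|F_t|+\sum_t|K_t|=O(\mu T).
\]
Hence only $O(\mu)$ lines are late in $T/4$ or more rounds. Take an entry $(i,j)$ outside these lines. In more than half of the rounds, neither its row nor its column is late, and then \eqref{eq:outside} gives $|L_{ij}-X^{(t)}_{ij}|\le\delta$. The median satisfies the same bound.

\paragraph{Running time.} Levels never exceed $\bar h+4T$. The entries of $X^{(t)}/\delta$ lie in $\frac18\Z$, and by Lemma~\ref{lem:refine}(i) they have absolute value at most $2T\cdot4^{\bar h+4T}$. So all $T$ calls to \Refine{} have inputs of polynomial length, and Remark~\ref{rem:precision} applies.
\end{proof}

\section{Recovery of Data Points and of the Entire Matrix}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
Section~\ref{sec:upper} shows that on any $(\gamma,\lambda)$-good pattern, an integer matrix of rank at most $k$ is recovered outside $m=C\lambda k$ lines, with $C\ge1$ absolute. Take $C_1=4C^2$.

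(a) By transposing, assume that $a\ge b$, so that $a\ge2m$. We may also assume that $a<n$. Let $g=\lfloor a/m\rfloor$, and place $g^2$ copies of the instance side by side. The rank is unchanged. For any block matrix $A=[A_1\cdots A_{g^2}]$, choose $W_c$ with $\|W_c\|\le1$ and $\ip{W_c}{A_c}=\|A_c\|_*$. Then
\[
\sum_c\|A_c\|_*\le\|A\|_*\cdot\big\|[W_1\cdots W_{g^2}]\big\|\le g\|A\|_* .
\]
Summing the inequality in Definition~\ref{def:good} over the blocks shows that the new pattern is $(\gamma,g\lambda)$-good. We therefore recover the enlarged matrix outside $gm\le a$ lines. Now take a majority vote over the copies of each entry. The number of original columns that lose at least half of their copies is at most $2m/g\le4m^2/a\le b$. The vote is correct outside these columns and the lost rows.

(b) We use Lepski's selection rule~\cite{Lep90}. For $t=-1,0,\dots,\lceil\log_2n\rceil$, run part~(a) with $a_t=2^t$ and $b_t=4m^2/2^t$. For a given row, call $t$ \emph{admissible} if, for every $t'\le t$, the estimates of that row from runs $t$ and $t'$ differ in at most $2b_{t'}$ entries. Output the estimate with the largest admissible index.

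Given $u$, choose $t\ge-1$ with $2^{t+1}\le u<2^{t+2}$. Run $-1$ loses no row, so runs $-1,\dots,t$ together lose at most $2^{t+1}-1<u$ rows. For every other row, the index $t$ is admissible. The selected estimate then differs from that of run $t$ in at most $2b_t$ entries, and so has at most $3b_t\le48m^2/u$ wrong entries. Summing over $u$ gives the total.
\end{proof}

For Corollary~\ref{cor:generic}, the point is that we now have access to small submatrices that are entirely clean. The regression method of~\cite{DPT21} does the rest.

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Let $\hat L$ be the output of Corollary~\ref{cor:points}(b). If the pattern is good, an $O(k^2\log n/n)$ fraction of its entries is wrong. Let $w=\lceil Ck^2\log n\rceil$, with $C=C(\eps)$ large. Choose uniformly at random a set $I_0$ of $k$ rows and a set $J$ of $w$ columns. The probability that $\hat L$ has an error in $I_0\times J$ is $O(k^5\log^2n/n)$, which is at most $0.01$ if $c$ is small. It thus suffices to analyze the next step with the true submatrix $L_{I_0,J}$, which is independent of $S$.

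Any $k$ of the columns $y_j\in\Z^k$ of $L_{I_0,J}$ are linearly independent. For such vectors, one can compute in polynomial time an invertible matrix $A$ such that the unit vectors $Ay_j/\|Ay_j\|$ have outer products whose sum is at least $\frac w{2k}I$ \cite[Lemma~2.2]{DPT21}. Choose rationals $\omega_j>0$ such that $v_j=\omega_jAy_j$ has norm in $[\frac12,1]$. Then every unit vector $z$ satisfies
\[
\sum_{j\in J}|\ip{v_j}z|\ge\sum_{j\in J}\ip{v_j}z^2\ge\frac w{8k}.
\]
Row $i$ of $L$ equals $c_i^\top L_{I_0,*}$ for a unique $c_i\in\R^k$. By the triangle inequality, $c_i$ is the unique minimizer of $c\mapsto\sum_{j\in J}\omega_j|M_{ij}-c^\top y_j|$, provided that
\begin{equation}\label{eq:row}
\sum_{j\in J}\xi_{ij}|\ip{v_j}z|>0\quad\text{for all unit vectors }z .
\end{equation}
By symmetrization and contraction, as in Lemma~\ref{lem:good}, the quantity $\sup_{\|z\|=1}\sum_{j\in J}(\gamma-\xi_{ij})|\ip{v_j}z|$ has expectation $O(\sqrt w)$. Changing one $\xi_{ij}$ changes it by at most $2$. By the bounded differences inequality, it is $O(\sqrt{w\log n})$ for all rows $i$ with probability at least $0.99$. For large $C$ this is less than $\gamma w/(8k)$, so \eqref{eq:row} holds for every $i$.

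Linear programming therefore yields the matrix $U$ with $L=UL_{I_0,*}$. The same procedure, applied to the transpose with a random set $J_0$ of $k$ columns, yields $V$ with $L=L_{*,J_0}V$. With probability at least $0.99$, $\hat L$ is also correct on $I_0\times J_0$. In that case $U\hat L_{I_0,J_0}V=L$. The failure probabilities add up to less than $0.1$.
\end{proof}

\section{Proof of the Lower Bound}

We use the following form of the planted clique conjecture, with constant edge density and binomial clique size. See~\cite{BBH18} for background.

\begin{conjecture}[Planted clique at density $\eps$]\label{conj:pc}
Fix $\alpha\in(0,1/2)$. Consider $G(2n,\eps)$, and the same random graph with a clique added on a set that contains each vertex independently with probability $n^{-1/2-\alpha}$. No randomized polynomial-time test distinguishes the two with advantage at least $1/2$ for all large $n$.
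\end{conjecture}

The reduction hides the planted clique among $k-1$ blocks of our own. A recovery algorithm cannot tell the blocks apart, so it cannot concentrate its errors on the one that matters.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that such an algorithm exists. Set
\[
w=n^{1/2-\eta/4},\qquad\pi'=\frac wn,\qquad\pi=\frac{\pi'}{1+(k-1)\pi'},\qquad m=2n^{1-\eta}.
\]
Since $k\le\sqrt n$, we have $\pi n=(1-o(1))w$. We build a test that contradicts Conjecture~\ref{conj:pc} for $\alpha=\eta/4$.

\paragraph{The test.} Split the vertices into two fixed halves, and let $A$ be the $n\times n$ adjacency matrix between them. Independently for each line, assign one of the labels $2,\dots,k$, each with probability $\pi$, or else no label. Set $M_{ij}=A_{ij}$ if row $i$ and column $j$ are both unlabeled, and $M_{ij}=1$ if they have the same label. Let all other entries be fresh $\mathrm{Bernoulli}(\eps)$ variables. Run the algorithm on $M$ to obtain $\hat L$.

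For each pair $(i,j)$, let $J$ be the support of row $i$ of $\hat L$, and let $I$ be the support of column $j$. Accept if some pair satisfies
\[
|I|,|J|\le m\qquad\text{and}\qquad\big\|(A-\eps\mathbf 1\mathbf 1^\top)_{I,J}\big\|\ge w/5 .
\]

\paragraph{No clique.} Fix sets $I,J$ of size at most $m$. Hoeffding's inequality and $1/4$-nets of the two unit spheres show that the norm above exceeds $t$ with probability at most $9^{2m}e^{-t^2/2}$. There are at most $(n+1)^{2m}$ such pairs of sets. So with probability $1-o(1)$, all of these norms are $O(\sqrt{m\log n})=o(w)$, and the test rejects.

\paragraph{Planted clique.} For the analysis, give label $1$ to the unlabeled lines that belong to the clique. A line receives this label with probability $(1-(k-1)\pi)\pi'=\pi$, so the $k$ labels are exchangeable. Let $L_{ij}=1$ if row $i$ and column $j$ carry the same label, and $L_{ij}=0$ otherwise. Then $\rank(L)\le k$. Given the labels, $M$ equals $1$ on the support of $L$ and has independent $\mathrm{Bernoulli}(\eps)$ entries elsewhere. This is the distribution in Problem~\ref{prob:main} when the adversary writes $1$ on all of $S$.

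Let $K$ be the lexicographically first smallest set of lines outside which $\hat L=L$. The event $\mathcal E=\{|K|\le kn^{1/2-\eta}\}$ has probability at least $2/3$. The law of $K$ given the labels depends only on $L$, and permuting the names of the labels does not change $L$. Hence
\[
\E\big[\mathbf 1_{\mathcal E}\cdot\#\{x\in K:x\text{ has label }1\}\big]\le n^{1/2-\eta}=o(w).
\]
By Markov's inequality and a Chernoff bound, the following all hold with probability at least $2/3-o(1)$: the event $\mathcal E$ occurs; at most $2w$ rows and at most $2w$ columns have label $1$; and at least $w/2$ rows and at least $w/2$ columns have label $1$ and are not in $K$.

Take a row $i$ and a column $j$ with label $1$ that are not in $K$. The support $J$ of row $i$ of $\hat L$ contains every column with label $1$ that is not in $K$. Moreover, $|J|\le2w+|K|\le m$ for large $n$. The same holds for $I$. So $(A-\eps\mathbf 1\mathbf 1^\top)_{I,J}$ contains a block with at least $w/2$ rows and columns, all of whose entries equal $1-\eps\ge1/2$. Its norm is at least $w/4$, and the test accepts. The advantage is at least $2/3-o(1)$, a contradiction.
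\end{proof}

\section{Discussion and Open Problems}

\subsection{The Optimal Number of Wrong Entries?}
Theorems~\ref{thm:exact} and~\ref{thm:lower} determine the number of lost lines, but they leave a gap for the number of wrong entries. For $n=d$, $p=1$ and fixed $\eps>0$, Corollary~\ref{cor:points} gives $O(k^2n\log n)$. A matrix supported on $k$ columns forces $\Omega(kn)$, since no corrupted entry in those columns can be inferred. Is $\tilde O(kn)$ achievable in polynomial time? The instance in Theorem~\ref{thm:lower} does not rule this out, as it has fewer than $kn$ nonzero entries. A positive answer would give a meaningful guarantee for $k\gg\sqrt n$.

\subsection{Complete Recovery up to Rank $\sqrt n$?}
The exponent $1/5$ in Corollary~\ref{cor:generic} comes from asking a random submatrix to contain no error at all. We do not know whether all matrices in general position can be recovered entirely up to rank $c\sqrt n$.

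\subsection{A Faster Algorithm?}
Algorithm~\ref{algo:main} may solve on the order of $N^2\log(B/\delta)$ convex programs, and we have not optimized the constants. The rescaling loop uses only the three properties in Lemma~\ref{lem:refine}. Any faster procedure with these properties would give the same recovery guarantee.

\end{document}
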